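# Planar minimizers of Allen–Cahn systems with degenerate connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded entire minimizers of $\Delta U=\nabla W(U)$ in the plane, with no hypothesis on the number or on the spectrum of the one-dimensional minimal connections. For smooth potentials, the diffuse interface stays at bounded distance from finitely many half-lines. For real analytic potentials, the profile along each half-line converges to a single connection, and we show that this can fail for $C^\infty$ potentials. For two wells, all minimizers are one-dimensional if and only if the set of minimal connections is connected. In particular, Schatzman's double layers exist without her spectral condition. The main technical result is a bound on the length of geodesics of a degenerate metric on a Hilbert space.

## 1. Introduction

A mixture with several stable phases is commonly modeled by the energy
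$$E(U;\Omega):=\int_\Omega e(U)\,dX,\qquad e(U):=\tfrac12|\nabla U|^2+W(U),$$
where $U$ takes values in $\mathbb R^m$ and $W\ge0$ vanishes at finitely many wells. Entire minimizers describe interfaces and junctions at the microscopic scale. The simplest ones are the *minimal connections*, which are one-dimensional transitions of least energy between two wells.

In the scalar case, De Giorgi's conjecture predicts that there is nothing else in low dimensions (see Ghoussoub and Gui [14] for the plane, and Savin [22] for minimizers up to dimension seven). For systems this is false. Alama, Bronsard and Gui [1] constructed, for symmetric potentials, planar *double layers*, whose profile changes from one connection to another along the interface.

Schatzman [23] removed the symmetry. She assumed that the connections are *non-degenerate*, namely that translations generate the whole kernel of the linearized operator. Fusco [10] and Monteil and Santambrogio [19] gave new proofs under essentially the same condition. Smyrnelis [25] obtained a minimizer without it, but only with convergence to a *set* of connections, up to uncontrolled translations. To get actual limits he assumes quadratic growth of the energy around that set.

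Triple junctions without symmetry were constructed by Alikakos and Geng [4] and by Sandier and Sternberg [21]. The latter also proved one-dimensional symmetry of two-phase minimizers when connections are unique. For three wells, Geng proved uniqueness of the blow-down [11], and then flatness of the ends and convergence of the profiles for unique, non-degenerate connections [12]. See [13] for a classification in the case of an explicit potential, and [3] for four-junctions.

Non-degeneracy is generic, but it is hard to check, and it fails whenever connections come in continuous families. To our knowledge, three questions have remained open without it.

1. Are the interfaces of a planar minimizer asymptotic to half-lines?
2. Does the profile converge along them?
3. For which double-well potentials are all planar minimizers one-dimensional?

This paper answers the three of them.

Our starting point is an idea of Cristoferi, Deutsch and Pignatelli [8, Section 4.1], who bound the Euclidean length of geodesics of a metric that degenerates at the wells. They cut the geodesic into dyadic layers, compare each piece with an explicit competitor, divide by the size of the weight on the layer, and sum a geometric series. No non-degeneracy is needed, only a doubling condition.

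Along an end, the curve $y\mapsto U(\cdot,y)$ is almost a geodesic in an infinite-dimensional space, and the wells are the minimal connections. They form a non-compact and possibly singular set. We therefore take the layers to be level sets of the remaining action, and the competitor to be a gradient line of a function on $\mathbb R^m$. The Łojasiewicz inequality replaces the doubling condition. Simon's convergence theorem [24] does not apply directly, since the equation has no first-order term in $y$; minimality makes up for this.

Two further ingredients come from elsewhere. We control translations by Gui's Hamiltonian identities [15], used for scalar ends in [16]. We move along continua of connections by a Sard-type argument that Sorrentino [26] and Fathi, Figalli and Rifford [9] used for the Mather quotient.

## 2. Assumptions and main results

Let $W:\mathbb R^m\to[0,\infty)$, and let
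$$d(p,q):=\inf\Big\{\int_0^1\sqrt{2W(\gamma)}\,|\gamma'|\,dt:\ \gamma(0)=p,\ \gamma(1)=q\Big\}.$$
We assume the following.

- **(H1)** $W$ is of class $C^\infty$, and $Z:=\{W=0\}$ is finite, with at least two elements.
- **(H2)** $D^2W(a)$ is positive definite for all $a\in Z$.
- **(H3)** There is $R_0$ such that $Z\subset B_{R_0}$ and $\nabla W(p)\cdot p\ge0$ for $|p|\ge R_0$.
- **(H4)** $d(a,a')<d(a,a'')+d(a'',a')$ for distinct $a,a',a''\in Z$.

**Remark 2.1.** Assumption (H4) prevents a third phase from wetting an interface, and is void for two wells. Assumption (H2) concerns the wells only. Nothing is assumed about the connections.

**Definition 2.2.** A *minimizer* is a map $U\in H^1_{\rm loc}\cap L^\infty(\mathbb R^2;\mathbb R^m)$ such that $E(U;\Omega)\le E(U+\varphi;\Omega)$ for all bounded open $\Omega$ and all $\varphi\in H^1_0\cap L^\infty(\Omega)$.

**Definition 2.3.** Given distinct wells $a^\pm$, let $\sigma:=d(a^-,a^+)$. Let $\mathcal X$ be the affine space of continuous $v:\mathbb R\to\mathbb R^m$ with $v-a^\pm\in H^1(\mathbb R_\pm)$, and set
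$$F(v):=\int_{\mathbb R}\Big[\tfrac12|v'|^2+W(v)\Big]dx-\sigma\ \ge0 .$$
The set of *minimal connections* is $\mathcal M:=\{F=0\}$. The set of *centered* ones is
$$\mathcal M_0=\mathcal M_0(a^-,a^+):=\Big\{z\in\mathcal M:\int_{\mathbb R}x|z'|^2dx=0\Big\}.$$
We write $\|\cdot\|$ and $\|\cdot\|_1$ for the norms of $L^2(\mathbb R)$ and $H^1(\mathbb R)$. The topology of $\mathcal X$ is that of $\|\cdot\|_1$.

We can now state the main result.

**Theorem 2.4.** *Assume (H1)–(H4), and let $U$ be a non-constant minimizer. There are finitely many half-lines $\ell_j=\{q_j+y\tau_j:y\ge0\}$ with distinct unit directions $\tau_j$, wells $a_j^-\ne a_j^+$, and constants $\kappa,c,C>0$ with the following properties. Set $U_j(x,y):=U(q_j+x\tau_j^\perp+y\tau_j)$.*

*(i) For all $X\in\mathbb R^2$,*
$$\operatorname{dist}(U(X),Z)+|\nabla U(X)|\le Ce^{-c\operatorname{dist}(X,\bigcup_j\ell_j)}.$$

*(ii) There is a connected component $\mathcal C_j$ of $\mathcal M_0(a_j^-,a_j^+)$ such that*
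$$\lim_{y\to\infty}\ \inf_{z\in\mathcal C_j}\|U_j(\cdot,y)-z\|_{H^1(-\kappa y,\kappa y)}=0 .$$

*(iii) If $W$ is real analytic, there are $z_j\in\mathcal C_j$ and $\gamma>0$ such that*
$$\|U_j(\cdot,y)-z_j\|_{H^1(-\kappa y,\kappa y)}\le Cy^{-\gamma}\qquad\text{for }y\ge1 .$$

For two wells, this leads to a classification.

**Theorem 2.5.** *Assume (H1)–(H3), with $Z=\{a^-,a^+\}$. After a rigid motion of the plane, every non-constant minimizer satisfies exactly one of the following.*

*(a) $U(x,y)=z(x)$ for some $z\in\mathcal M_0$.*

*(b) There are distinct components $\mathcal C^\pm$ of $\mathcal M_0$ such that $\operatorname{dist}_{H^1}(U(\cdot,y),\mathcal C^\pm)\to0$ as $y\to\pm\infty$.*

*Minimizers of type (b) exist if and only if $\mathcal M_0$ is disconnected. Thus all minimizers are one-dimensional if and only if $\mathcal M_0$ is connected.*

**Corollary 2.6.** *In the setting of Theorem 2.5, suppose that $\mathcal M_0$ is disconnected, and that either $\mathcal M_0$ is countable or $W$ is real analytic. Then there are a minimizer $U$ and $z^-\ne z^+$ in $\mathcal M_0$ such that $\|U(\cdot,y)-z^\pm\|_1\to0$ as $y\to\pm\infty$.*

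**Remark 2.7.** If $\mathcal M_0$ has two elements, this is Schatzman's theorem for smooth potentials without the spectral condition, and without her exponential rate in $y$. The relative shift of the two limits, an unknown in [23], is determined here: both are centered on the same line.

Finally, analyticity cannot be dropped.

**Theorem 2.8.** *There are a double-well potential on $\mathbb R^4$ satisfying (H1)–(H3) and a minimizer of type (b) such that $U(\cdot,y)$ has no limit as $y\to+\infty$, even up to translations.*

## 3. Preliminaries

Throughout, $c$ and $C$ are positive constants that may change from line to line. Fix $\rho>0$ such that the balls $B_{3\rho}(a)$, $a\in Z$, are disjoint and $D^2W\ge c\,\mathrm{Id}$ on them. Fix $\delta>0$ such that $d(p,a)\le2\delta$ implies $|p-a|\le\rho$ for $a\in Z$.

### 3.1. Minimizers

A minimizer solves $\Delta U=\nabla W(U)$ and has bounded derivatives of all orders. Its stress tensor
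$$T_{ik}:=e(U)\delta_{ik}-\partial_iU\cdot\partial_kU$$
is symmetric and divergence free.

**Lemma 3.1.** *Let $U$ be a minimizer and let $a\in Z$.*

*(i) If $|U-a|\le\rho$ on the boundary of a bounded Lipschitz domain, then the same holds inside.*

*(ii) If $|U-a|\le\rho$ in $B_r(X)$, then $|U-a|+|\nabla U|+|\nabla^2U|\le Ce^{-cr}$ at $X$.*

*(iii) There is $\eta>0$ such that, if $r\ge1$ and $E(U;B_r(X))\le\eta r$, then $U$ is within $\rho$ of a single well in $B_{r/2}(X)$.*

*(iv) $E(U;B_r(X))\le Cr$ for $r\ge1$.*

*Proof.* Part (i) is the maximum principle of Alikakos and Fusco [2]. Part (ii) follows from $\Delta|U-a|^2\ge c|U-a|^2$ and interior estimates.

For (iii), some circle of radius in $(r/2,r)$ carries energy at most $2\eta$. Its image has $d$-length at most $2\eta$ and contains a point where $W\le\eta$. For small $\eta$, (i) applies.

For (iv), compare with a map equal to a well in $B_{r-1}(X)$. ∎

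### 3.2. Blow-downs

For $P\in BV_{\rm loc}(\mathbb R^2;Z)$, let $\mu_P:=d(P^-,P^+)\,\mathcal H^1\llcorner J_P$. We call $P$ a *cone* if it is $0$-homogeneous.

**Theorem 3.2.** *Let $U$ be a minimizer and $R_n\to\infty$. Along a subsequence, $U(R_n\cdot)\to P$ in $L^1_{\rm loc}$ for some $P\in BV_{\rm loc}(\mathbb R^2;Z)$, and the measures $B\mapsto R_n^{-1}E(U;R_nB)$ converge weakly$^*$ to $\mu_P$. The partition $P$ minimizes $\mu_P$ under compactly supported changes. The ratio $\mu_P(B_r)/r$ is non-decreasing, and it is constant only if $P$ is a cone.*

This is a standard consequence of Baldo's $\Gamma$-convergence theorem [6] and of the monotonicity formula for stationary varifolds [5]; compare [21]. One glues a recovery sequence to $U(R_n\cdot)$ in a layer of width $1/R_n$ chosen by averaging. The cost is $o(1)$, since $W(tp+(1-t)q)\le C(W(p)+|p-q|^2)$ on bounded sets.

By Lemma 3.1, the convergence is locally uniform outside $\operatorname{supp}\mu_P$.

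### 3.3. Gradient lines and double layers

**Theorem 3.3** (Łojasiewicz [18]; see also [17]). *Let $f\ge0$ be real analytic on a ball $B$ centered at $p_0$, with $f(p_0)=0$. There are a closed ball $B'\subset B$ centered at $p_0$, $\theta\in(0,1/4]$ and $C>0$ with the following property. The trajectory of $-\nabla f$ issuing from $p\in B'$ stays in $B$, has length at most $Cf(p)^\theta$, and converges to a zero $\pi(p)$ of $f$. The map $\pi$ is continuous.*

**Theorem 3.4** (Smyrnelis [25, Theorem 1.2]). *Assume (H1)–(H3), with two wells. Let $\mathcal M=\mathcal M^-\cup\mathcal M^+$, where $\mathcal M^\pm$ are non-empty and at $L^2$-distance $\delta_*>0$. Then the action*
$$\int_{\mathbb R}\Big[\tfrac12\|u'\|^2+F(u)\Big]dy$$
*has a minimizer among the $H^1_{\rm loc}$ curves in $\mathcal X+L^2$ that lie within $\delta_*/4$ of $\mathcal M^\pm$ for large $\pm y$. The map $U(x,y):=u(y)(x)$ is a classical solution and is minimal under compactly supported perturbations. Moreover $\frac12\|u'\|^2=F(u)$, and $\operatorname{dist}_{L^2}(u(y),\mathcal M^\pm)\to0$ as $y\to\pm\infty$.*

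Here $|U|\le R_0$, since otherwise the projection onto $\overline{B}_{R_0}$ would lower the action. So $U$ is a minimizer in the sense of Definition 2.2.

## 4. Technical results

In this section the wells $a^\pm$ are fixed.

### 4.1. Minimal connections

Every $z\in\mathcal M$ satisfies $z''=\nabla W(z)$ and $|z'|^2=2W(z)$. By (H2), it converges exponentially to the wells, locally uniformly with respect to $z$.

**Lemma 4.1.**

*(i) If $F(v)\le\delta$ and $d(v(x_0),a^\pm)\le\delta$, then $|v(x)-a^\pm|\le\rho$ for $\pm(x-x_0)\ge0$.*

*(ii) If $F(v_n)\to0$, there are $\xi_n\in\mathbb R$ such that a subsequence of $v_n(\cdot+\xi_n)$ converges to an element of $\mathcal M_0$. The set $\mathcal M_0$ is compact.*

*Proof.* (i) Take the sign $+$. The energy of $v$ on $(-\infty,x_0)$ is at least $\sigma-\delta$, so the energy on $(x_0,\infty)$ is at most $2\delta$. Hence $d(v(x),a^+)\le2\delta$ for $x\ge x_0$.

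(ii) Translate so that $0$ is the first point where $|v_n-a^-|=\rho$. A subsequence converges locally uniformly to a non-constant $z$ of finite energy, which joins $a^-$ to a well $a$. By lower semicontinuity,
$$\sigma\ge\int\Big[\tfrac12|z'|^2+W(z)\Big]dx+d(a,a^+).$$
This excludes $a=a^-$, and (H4) then forces $a=a^+$. Thus $z\in\mathcal M$ and no energy is lost. It follows that $v_n'\to z'$ in $L^2$ and that the tails of $v_n$ have uniformly small energy. By (H2), $\|v_n-z\|_1\to0$.

The center $\sigma^{-1}\int x|z'|^2dx$ is continuous on $\mathcal M$ and shifts with translations. This lets us take $z\in\mathcal M_0$, and gives the compactness of $\mathcal M_0$. ∎

Next, we reduce $F$ to a function on $\mathbb R^m$. No spectral condition is needed for this.

**Lemma 4.2.** *Let $z\in\mathcal M$. There are a ball $B$ centered at $z(0)$, $r_0>0$, and a smooth map $\zeta:\overline B\to\mathcal X$ with $\zeta(p)(0)=p$ and $\zeta(z(0))=z$, such that $f:=F\circ\zeta$ satisfies*
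$$c\|\varphi\|_1^2\le F(\zeta(p)+\varphi)-f(p)\le C\|\varphi\|_1^2\tag{4.1}$$
*whenever $p\in B$, $\varphi(0)=0$ and $\|\varphi\|_1\le r_0$. The maps $\zeta(p)$ are uniformly Lipschitz and converge exponentially to $a^\pm$, uniformly in $p$. If $W$ is real analytic, so is $f$.*

*Proof.* The functional $F$ is smooth on $\mathcal X$. If $W$ is analytic, then $F$ is analytic near $z$, because $H^1\subset L^\infty$ and $W$ extends holomorphically around the closure of $z(\mathbb R)$.

The form $Q(\varphi):=\int(|\varphi'|^2+D^2W(z)\varphi\cdot\varphi)\,dx$ is non-negative. By (H2), it is a compact perturbation of a coercive form on $H^1$.

Suppose that $\varphi(0)=0$ and $Q(\varphi)=0$. Then $\varphi\mathbf 1_{\mathbb R_+}$ and $\varphi\mathbf 1_{\mathbb R_-}$ both belong to $H^1$ and both minimize $Q$. Each solves $\varphi''=D^2W(z)\varphi$ on $\mathbb R$ and vanishes on a half-line, so $\varphi=0$. Hence $Q$ is coercive on $\{\varphi(0)=0\}$.

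The implicit function theorem now gives, for $p$ near $z(0)$, a critical point $\zeta(p)$ of $F$ on $\{v(0)=p\}$ that depends smoothly, respectively analytically, on $p$. Taylor's formula gives (4.1). Finally, $\zeta(p)$ solves $v''=\nabla W(v)$ on both half-lines and is uniformly close to $z$. This gives the Lipschitz bound and the decay. ∎

We call $\zeta$ a *chart* at $z$. Every $v$ near $z$ can be written as $\zeta(v(0))+\varphi$ with $\varphi$ as in (4.1). In particular, near $z$, the set $\mathcal M$ coincides with $\zeta(\{f=0\})$.

### 4.2. Paths of small action

**Definition 4.3.** A *$\Lambda$-path* is a $\Lambda$-Lipschitz map $w:\mathbb R\times[s,t]\to\mathbb R^m$ with $w(\cdot,y)\in\mathcal X$ and $|w(x,y)-a^\pm|\le\Lambda e^{-|x|/\Lambda}$ for $\pm x\ge0$. Its *action* is
$$\mathcal A(w):=\int_s^t\Big[\tfrac12\|\partial_yw\|^2+F(w(\cdot,y))\Big]dy .$$

Paths can be reversed and concatenated, and waiting at a point of $\mathcal M$ costs nothing. A *segment* is a linear interpolation in unit time. We use three estimates.

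- **(P1)** If $z\in\mathcal M$ and $\|v-z\|_1\le1$, the segment from $v$ to $z$ has action at most $C\|v-z\|_1^2$. Indeed, $z$ is a critical point of $F$.
- **(P2)** For $v$ near the center of a chart, the segment from $v$ to $\zeta(v(0))$ has action at most $CF(v)$. This follows from (4.1).
- **(P3)** Let $\gamma$ be a Lipschitz curve in $B$, and let $\varepsilon\in(0,1)$. Running along $\gamma$ with speed $\sqrt{f+\varepsilon}$ and composing with $\zeta$ gives a path of action at most $C\int_\gamma\sqrt{f+\varepsilon}$. It is a $\Lambda$-path, with $\Lambda$ depending only on the chart.

**Lemma 4.4.** *Let $\mathcal K\subset\mathcal M$ be compact and connected. There is $\Lambda$ such that any two points of $\mathcal K$ are joined by $\Lambda$-paths of arbitrarily small action.*

*Proof.* Cover $\mathcal K$ by finitely many charts. Take $\Lambda$ so large that the paths in (P3), and the segments between points of these charts, are $\Lambda$-paths.

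Fix $z_0\in\mathcal K$, and let $D(v)$ be the infimum of the action of $\Lambda$-paths from $z_0$ to $v$. By (P3), in each chart,
$$|D(\zeta(p))-D(\zeta(q))|\le C\int_\gamma\sqrt f$$
for every Lipschitz curve $\gamma$ from $p$ to $q$. Hence $D$ is continuous on $\mathcal K$, and $D(\mathcal K)$ is Lebesgue negligible by Lemma A.1. Since $D(\mathcal K)$ is an interval containing $0$, it equals $\{0\}$. ∎

### 4.3. A bound on the length

The following is our version of the layer argument of [8]. The function $G$ will be the remaining action, and $\sqrt{-G'}$ plays the role of the degenerate weight.

**Lemma 4.5.** *Let $u$ be a $C^1$ curve in $\mathcal X+L^2$ defined on $[y_0,\infty)$. Let $G$ be a positive $C^1$ function decreasing to $0$. Suppose that, for some $\beta\in(1/2,1)$,*
$$\|u'\|^2\le-2G',\qquad G\le C(-G')^\beta .$$
*Then $\int_y^\infty\|u'\|\le Cy^{-\gamma}$ for large $y$, where $\gamma:=\frac{2\beta-1}{2(1-\beta)}$.*

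*Proof.* Consider the layers $I_k:=\{2^{-k-1}<G\le2^{-k}\}$. On $I_k$ the weight satisfies $\sqrt{-G'}\ge c\,2^{-k/(2\beta)}$, while
$$\int_{I_k}\sqrt{-G'}\,\|u'\|\,dy\le\sqrt2\int_{I_k}(-G')\,dy\le2^{-k}.$$
Dividing by the weight, we get
$$\int_{I_k}\|u'\|\,dy\le C2^{-k(1-\frac1{2\beta})},\qquad |I_k|\le C2^{k(\frac1\beta-1)} .$$
Let $y\in I_k$ be large. Summing the second bound over the earlier layers gives $y\le C2^{k(1/\beta-1)}$. Summing the first over the later layers concludes the proof. ∎

## 5. Flatness of the ends

This section proves parts (i) and (ii) of Theorem 2.4. Let $U$ be a non-constant minimizer. We first locate its ends; for three wells, compare [11].

**Proposition 5.1.** *As $R\to\infty$, $U(R\cdot)$ converges to a non-constant minimizing cone with finitely many rays.*

*Proof.* **Step 1: All blow-downs are cones.** Set $\Theta(R):=R^{-2}\int_0^RE(U;B_s)\,ds$, which is bounded for $R\ge1$. Along a blow-down sequence, $\Theta(R_nr)$ converges, locally uniformly in $r>0$, to
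$$\Theta_P(r):=\int_0^1t\,\frac{\mu_P(B_{rt})}{rt}\,dt .$$
This function is non-decreasing. If it is constant on $[1,\infty)$, then $P$ is a cone. In that case $P$ has finitely many rays, and $\Theta_P$ is half the sum of their weights. Hence $\Theta_P$ belongs to a finite set $\Sigma$ independent of $P$.

Suppose that $\Theta$ has no limit. Choose $\theta_1<\theta_0$ strictly between its lower and upper limits, with $\theta_0\notin\Sigma$. There are $R_n<R_n'$ tending to infinity with
$$\Theta(R_n)=\theta_0,\qquad\Theta(R_n')=\theta_1,\qquad\Theta\le\theta_0\ \text{ on }[R_n,R_n'].$$
Blow down along $R_n$. Monotonicity of $\Theta_P$ forces $R_n'/R_n\to\infty$. Then $\Theta_P\equiv\theta_0$ on $[1,\infty)$, contradicting $\theta_0\notin\Sigma$.

Thus $\Theta$ converges, and all blow-downs are cones. The limit of $\Theta$ is positive, since otherwise Lemma 3.1(iii) and (ii) would make $U$ constant.

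**Step 2: Rays are separated.** Consider a sector of opening less than $\pi$, with unit edges $\tau,\tau'$ and phase $a''$. Let the adjacent phases be $a$ and $a'$, possibly equal. Filling the triangle with vertices $0,\tau,\tau'$ with the phase $a$, minimality gives
$$d(a,a'')+d(a'',a')\le d(a,a')+d(a,a'')|\tau-\tau'| .$$
By (H4), all sectors of all blow-downs have opening at least some $\alpha\in(0,1)$.

**Step 3: Rays do not turn.** Choose blow-downs $P_n$ with $U(2^n\cdot)-P_n\to0$ in $L^1_{\rm loc}$. By Step 1, also $P_{n+1}-P_n\to0$. By Step 2, for large $n$ the $P_n$ have the same cyclic list of phases, and their rays satisfy $|\tau_j^{n+1}-\tau_j^n|\to0$.

For $2^n\le R<2^{n+1}$, let $N_j(R)$ be the flux of $T$ through the arc of $\partial B_R$ of half-opening $\alpha/2$ centered at $R\tau_j^n$. By Lemma 3.1, $|T|\le Ce^{-c2^n}$ on this annulus at angular distance at least $\alpha/3$ from the rays. Since $\operatorname{div}T=0$, the flux $N_j(R)$ has a limit $N_j$ as $R\to\infty$.

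Take a subsequence along which $U(2^n\cdot)\to P$. Suppose that the $j$-th ray of $P$ is $\tau=(0,1)$, with weight $\sigma_j$. In a thin rectangle around a portion of this ray, the rescaled energy tends to $\sigma_j$ times the height. The terms $\frac12|\partial_xU|^2+W(U)$ already account for this amount, because every horizontal segment joins the two phases. Hence the rescaled integral of $|\partial_yU|^2$ vanishes in the limit.

Near the ray, the rescaled field $T\,X/|X|$ therefore converges to $\sigma_j\tau\,\mathcal H^1$ on the ray. Averaging $N_j(R)$ over $[2^n,2^{n+1}]$ gives $N_j=\sigma_j\tau$. So $\tau_j^n$ converges for every $j$, and the claim follows. ∎

Fix one ray of the cone and rotate it to $(0,1)$. Let $a^-$ and $a^+$ be the phases on its left and right. Choose $\kappa\in(0,1)$ such that $\{|x|\le5\kappa y\}$ contains no other ray. For every small $\kappa'>0$, Lemma 3.1 gives, with constants depending on $\kappa'$,
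$$|U-a^\pm|+|\nabla U|+|\nabla^2U|\le Ce^{-cy}\qquad\text{for }\kappa'y\le\pm x\le4\kappa y,\ y\text{ large}.\tag{5.1}$$
Let $\chi$ be a smooth cut-off equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $y\ge y_0$, with $y_0$ large, and $\pm x\ge0$, define
$$V:=a^\pm+\chi\Big(\frac{|x|}{\kappa y}\Big)(U-a^\pm),\qquad u(y):=V(\cdot,y),\qquad g:=\tfrac12\|u'\|^2+F(u).$$
Then $V=U$ for $|x|\le2\kappa y$. The convergence of the energies gives
$$\int_R^{2R}g\,dy=o(R).\tag{5.2}$$

**Proposition 5.2.** *After a horizontal translation of the origin, the following hold.*

*(i) $|V-a^\pm|+|\nabla V|+|\nabla^2V|\le Ce^{-c|x|}$ for $\pm x\ge0$ and $y\ge y_0$.*

*(ii) $g$ is integrable and tends to $0$. The curve $u$ is precompact in $\mathcal X$, and its limit set $\mathcal L$ is a compact connected subset of $\mathcal M_0$.*

*(iii) If $w$ is a $\Lambda$-path on $[s,t]\subset[y_0,\infty)$ from $u(s)$ to $u(t)$, then*
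$$\int_s^tg\,dy\le\mathcal A(w)+Ce^{-cs},\tag{5.3}$$
*where $c$ and $C$ depend on $\Lambda$, but not on $s$ or $t$.*

*Proof.* We use a conservation law to pin the interface at suitable heights, and then minimality to reach all heights.

**Step 1: Conservation laws.** Let $T$ now be the stress tensor of $V$. It is supported in $\{|x|\le3\kappa y\}$, and $\operatorname{div}T=O(e^{-cy})$ by (5.1). Set
$$I:=\int T_{12}\,dx,\qquad S:=\int T_{22}\,dx,\qquad M:=\int xT_{22}\,dx .$$
Then $I'$, $S'$ and $M'-I$ are all $O(e^{-cy})$. Moreover,
$$|I|\le2\sqrt{(\sigma+g)g},\qquad|S-\sigma|\le g,$$
and $\liminf g=0$ by (5.2). Therefore $I=O(e^{-cy})$, $S\to\sigma$, and $M$ has a finite limit $\sigma x_0$. Moving the origin to $(x_0,0)$ and repeating the construction of $V$, we may assume that $M\to0$.

**Step 2: Localization at good heights.** Call a sequence $y_n\to\infty$ *good* if
$$\eta_n:=g(y_n)+\sup_{1\le r\le y_n/2}\frac1r\int_{y_n-r}^{y_n+r}g\,dy\to0 .$$
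Good sequences exist, by (5.2) and the weak $L^1$ estimate for the maximal function.

Take one. By Lemma 4.1, along a subsequence, $u(y_n)(\cdot+\xi_n)\to z\in\mathcal M_0$. By (5.1), $\xi_n=o(y_n)$. Choose $L\ge2$ such that every element of $\mathcal M_0$ is within $d$-distance $\delta/4$ of $a^\pm$ for $\pm x\ge L$. We claim that, for large $n$ and all $r\in[L,\kappa y_n/4]$,
$$|V-a^\pm|\le\rho\quad\text{on }\{\pm(x-\xi_n)\ge2r,\ |y-y_n|\le r/2\}.\tag{5.4}$$

Take the sign $+$. By the Cauchy–Schwarz inequality,
$$\int_{y_n-r}^{y_n+r}\!\int_{\mathbb R}\sqrt{2W(V)}\,|\partial_yV|\,dx\,dy\le Cr\sqrt{\eta_n}.$$
So there is $x_*\in(\xi_n+r,\xi_n+2r)$ such that the image of $\{x_*\}\times[y_n-r,y_n+r]$ has $d$-length at most $C\sqrt{\eta_n}\le\delta/2$. Since $d(V(x_*,y_n),a^+)\le\delta/2$, we have $d(V,a^+)\le\delta$ on this whole segment.

Next, choose $y'\in(y_n-r,y_n-r/2)$ and $y''\in(y_n+r/2,y_n+r)$ at which $g\le2\eta_n\le\delta$. By Lemma 4.1(i), $|V-a^+|\le\rho$ on $[x_*,\infty)\times\{y',y''\}$. Together with (5.1), this gives $|U-a^+|\le\rho$ on the boundary of
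$$\{x_*<x<2\kappa y,\ y'<y<y''\}.$$
Lemma 3.1(i) gives the same bound inside, and (5.1) gives it for $x\ge2\kappa y$. This proves (5.4).

We apply Lemma 3.1(ii) in the balls of radius $r/2$ centered at $(\xi_n\pm3r,y_n)$, and (5.1) further out. This yields
$$|V-a^\pm|+|\nabla V|\le Ce^{-c|x-\xi_n|}\qquad\text{for }y=y_n,\ \pm(x-\xi_n)\ge0.\tag{5.5}$$

**Step 3: The translations tend to zero.** We have
$$M(y_n)=\xi_nS(y_n)+\int x\,T_{22}(x+\xi_n,y_n)\,dx .$$
Since $g(y_n)\to0$, the functions $T_{22}(\cdot+\xi_n,y_n)$ converge in $L^1$ to $\frac12|z'|^2+W(z)=|z'|^2$. By (5.5), the last integral tends to $\int x|z'|^2dx=0$. Step 1 now gives $\xi_n\to0$.

Thus every good sequence has a subsequence along which $u(y_n)\to z\in\mathcal M_0$, estimate (5.5) holds with $\xi_n=0$, and
$$|V-a^\pm|\le\rho\qquad\text{for }\pm x\ge2L+1,\ |y-y_n|\le1.\tag{5.6}$$

**Step 4: Comparison.** Let $w$ be as in (iii). On the trapezoid $\Omega:=\{|x|<2\kappa y,\ s<y<t\}$, set
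$$\widetilde w:=\psi w+(1-\psi)U,\qquad\psi:=\chi\big(2|x|/(\kappa y)\big).$$
Then $\widetilde w=U$ on $\partial\Omega$, and $\widetilde w=w$ for $|x|\le\kappa y$. In the rest of $\Omega$, (5.1) and Definition 4.3 give $e(\widetilde w)\le e(w)+Ce^{-cy}$. Hence
$$E(V;\mathbb R\times(s,t))\le E(U;\Omega)+Ce^{-cs}\le E(w;\mathbb R\times(s,t))+Ce^{-cs}.$$
Subtracting $\sigma(t-s)$ proves (5.3).

**Step 5: Conclusion.** Take a good sequence as in Step 3. For $l\gg n$, join $u(y_n)$ to $z$ by a segment, wait at $z$, and reach $u(y_l)$ by another segment. By (5.5), this is a $\Lambda$-path with $\Lambda$ independent of $n$ and $l$. Its action is bounded by (P1). So (5.3) shows that $g$ is integrable.

We can now choose $y_n\in[n,n+1]$ with $g(y_n)\to0$. This sequence and all its subsequences are good. Hence (5.6) holds for all large $n$, that is, at all large heights. Lemma 3.1(ii) and (5.1) give (i).

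By (i), $g$ is Lipschitz, so $g\to0$. Then every sequence $y_n\to\infty$ is good. By Step 3, $u$ is precompact and $\mathcal L\subset\mathcal M_0$. The limit set of a precompact continuous curve is compact and connected. ∎

*Proof of Theorem 2.4(i) and (ii).* Apply Proposition 5.2 to each ray. Let $\ell_j$ be the resulting half-line $\{x=0,\ y\ge0\}$, and let $\mathcal C_j$ be the component containing $\mathcal L$. This gives (ii).

By Propositions 5.1 and 5.2, $U$ is within $\rho$ of a well at all points far enough from $\bigcup_j\ell_j$. Lemma 3.1(ii) then gives (i). ∎

## 6. Convergence of the profiles

*Proof of Theorem 2.4(iii).* We keep the notation of Proposition 5.2.

**Step 1: The competitor.** Let $z\in\mathcal L$, and let $\zeta$ be a chart at $z$. The function $f=F\circ\zeta$ is analytic. Let $B'$, $\theta$ and $\pi$ be given by Theorem 3.3. The set $\mathcal K:=\zeta(\pi(B'))$ is a compact connected subset of $\mathcal M$ containing $z$.

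Choose a neighborhood $\mathcal N_z$ of $z$ in which (P2) holds, $F\le1$, and $v(0)\in B'$. Suppose that $u(s)\in\mathcal N_z$, and set $p:=u(s)(0)$. By (4.1), $f(p)\le F(u(s))$.

Fix $\varepsilon>0$ and heights $y_l\to\infty$ with $u(y_l)\to z$. For large $l$, we join $u(s)$ to $u(y_l)$ in four stages.

1. We take the segment from $u(s)$ to $\zeta(p)$. By (P2), it costs at most $CF(u(s))$.
2. We follow the image under $\zeta$ of the gradient line from $p$ to $\pi(p)$. This line has length at most $Cf(p)^\theta$, and $f\le f(p)$ on it. By (P3), it costs at most $Cf(p)^{1/2+\theta}+\varepsilon$.
3. We go from $\zeta(\pi(p))$ to $z$. By Lemma 4.4, this costs at most $\varepsilon$.
4. We wait at $z$ until height $y_l-1$, and take the segment to $u(y_l)$. By (P1), the cost tends to $0$ as $l\to\infty$.

By Proposition 5.2(i), this is a $\Lambda$-path with $\Lambda$ independent of $s$, $\varepsilon$ and $l$. We apply (5.3) and let $l\to\infty$, and then $\varepsilon\to0$. With $\beta:=\frac12+\theta\in(\frac12,\frac34]$, we obtain
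$$\int_s^\infty g\,dy\le CF(u(s))^\beta+Ce^{-cs}.\tag{6.1}$$
Finitely many sets $\mathcal N_z$ cover $\mathcal L$, and their union contains $u(s)$ for large $s$. Taking the worst constants, (6.1) holds for all large $s$.

**Step 2: Finite length.** Set $G(s):=\int_s^\infty g\,dy+e^{-cs}$, with $c$ as in (6.1). Then $-G'=g+ce^{-cs}$, so
$$\|u'\|^2\le-2G',\qquad G\le C(-G')^\beta .$$
By Lemma 4.5, $u$ has finite length in $L^2$. Its limit $z_j$ belongs to $\mathcal L$, and $\|u(y)-z_j\|\le Cy^{-\gamma}$.

By Proposition 5.2(i), $u(y)-z_j$ is bounded in $H^2$. Interpolation gives the estimate in $H^1$, with exponent $\gamma/2$. ∎

## 7. The case of two wells

*Proof of Theorem 2.5.* **Step 1: The two ends are aligned.** A non-constant minimizing two-phase cone in the plane is a pair of half-planes. After a rotation, $U$ therefore has two vertical ends, lying on lines $x=x_\pm$, with $a^-$ on the left.

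By Theorem 2.4(i), $U$ converges to the wells exponentially in $|x|$, uniformly in $y$. So we can define $u$, $g$, $I$ and $M$ as in Section 5, with $U$ in place of $V$ and for all $y\in\mathbb R$. Now $I'=0$ and $M'=I$ exactly. Since $I\to0$ at infinity, $M$ is constant. Its limits at $\pm\infty$ are $\sigma x_\pm$, so $x_+=x_-$.

After a translation, $u(y)$ approaches components $\mathcal C^\pm$ of $\mathcal M_0$ as $y\to\pm\infty$. If they are distinct, we are in case (b), and $U$ is not one-dimensional.

**Step 2: Equal components.** Suppose that $\mathcal C^+=\mathcal C^-$. Choose $y_n^\pm\to\pm\infty$ with $u(y_n^\pm)\to z^\pm\in\mathcal C^+$, and fix $\varepsilon>0$. By Lemma 4.4, a path of action at most $\varepsilon$ joins $z^-$ to $z^+$. Adding two segments and a waiting time gives a path $w_n$ on $[y_n^-,y_n^+]$ from $u(y_n^-)$ to $u(y_n^+)$, with $\mathcal A(w_n)\le\varepsilon+o(1)$.

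Glue $w_n$ to $U$ at $|x|=R$ and let $R\to\infty$. Minimality gives
$$\int_{y_n^-}^{y_n^+}g\,dy\le\varepsilon+o(1).$$
Hence $g\equiv0$, which is case (a).

**Step 3: Existence.** Case (b) requires $\mathcal M_0$ to be disconnected. Conversely, suppose that $\mathcal M_0$ is the disjoint union of non-empty compact sets $\mathcal K^\pm$. Let $\mathcal M^\pm$ be the sets of their translates. Since $\|z-\widetilde z(\cdot-\xi)\|\to\infty$ as $|\xi|\to\infty$, uniformly for $z,\widetilde z\in\mathcal M_0$, the sets $\mathcal M^\pm$ are at positive $L^2$-distance.

Theorem 3.4 provides a non-constant minimizer with $\partial_yU\in L^2(\mathbb R^2)$. Along each end, the tangential derivative tends to zero while the normal one does not, by Proposition 5.2. So the ends are vertical. Then $\mathcal C^\pm\subset\mathcal K^\pm$, and $U$ is of type (b). ∎

*Proof of Corollary 2.6.* Take a minimizer of type (b). If $\mathcal M_0$ is countable, its components are points. If $W$ is analytic, apply Theorem 2.4(iii). ∎

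## 8. A smooth potential whose profile does not converge

We force the profile to spiral around a circle of connections by placing obstacles in its way. Obstacles are used in [8, Section 4.1] to produce geodesics of infinite length, and the spiral goes back to an example of Palis and de Melo [20]. The unperturbed potential is a variant of a calibrated model from field theory [7].

*Proof of Theorem 2.8.* **Step 0: The potential.** Write $p=(p_1,\hat p)\in\mathbb R\times\mathbb R^3$, and set
$$\Phi(p):=p_1-\tfrac13p_1|p|^2,\qquad W_0:=\tfrac12|\nabla\Phi|^2+(1-|p|^2)^2 .$$
The polynomial $W_0$ satisfies (H1)–(H3), with wells $a^\pm=(\pm1,0)$. Completing the square gives $\sigma=4/3$ and
$$F_0(v)=\int\Big[\tfrac12|v'-\nabla\Phi(v)|^2+(1-|v|^2)^2\Big]dx .$$
Its centered minimal connections are
$$z_\omega(x):=\big(\tanh(2x/3),\ \operatorname{sech}(2x/3)\,\omega\big),\qquad\omega\in\mathbb S^2 .$$

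On $\mathbb S^2$, let $\vartheta$ be the longitude and $t:=1/|\omega_3|$. Let $\psi\ge0$ be smooth and $2\pi$-periodic, with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,4]$. Choose $h\in C^\infty(\mathbb S^2;[0,\infty))$, vanishing exactly on the equator and at the poles, such that
$$h=e^{-t}\psi(t-\vartheta)+e^{-4t}\qquad\text{for }2\le t<\infty .$$
Let $\chi_0\in C_c^\infty(\{\hat p\neq0\})$ be non-negative, depend only on $p_1$ and $|\hat p|$, and equal $1$ near $\{0\}\times\mathbb S^2$. For small $\varepsilon>0$, define
$$W:=W_0+\varepsilon K,\qquad K(p):=\chi_0(p)\,h(\hat p/|\hat p|).$$
Then (H1)–(H3) hold, $F(v)=F_0(v)+\varepsilon\int K(v)\,dx$, and $\mathcal M_0=\{z_\omega:h(\omega)=0\}$. The constants below do not depend on $\varepsilon$.

Let $D_h(\omega)$ be the infimum of $\int_\gamma\sqrt h$ over curves from $\omega$ to the equator. Following a meridian, or a spiral on which $t-\vartheta$ is constant, we find for $t\ge2$
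$$D_h\le Ce^{-t/2},\qquad\text{and}\qquad D_h\le Ce^{-2t}\ \text{ if }\psi(t-\vartheta)=0.\tag{8.1}$$

**Step 1: A label for almost minimal profiles.** Let $\omega(v)$ be the direction of the vector $\int|\hat v|\hat v\,dx$. It is invariant under translations and satisfies $\omega(z_\omega)=\omega$. It is Lipschitz for the $L^2$ norm near the translates of the $z_\omega$. We claim that, if $F_0(v)$ is small, then for some $\xi$
$$\|v-z_{\omega(v)}(\cdot-\xi)\|_1\le C\sqrt{F_0(v)}.\tag{8.2}$$

Since $p\cdot\nabla\Phi(p)=p_1(1-|p|^2)$, the formula for $F_0$ gives $\|1-|v|^2\|_1\le C\sqrt{F_0(v)}$. By Lemma 4.1, a translate of $v$, still denoted by $v$, is close to some $z_{\omega_0}$. Take the chart for $W_0$ there, and let $p:=v(0)$.

By (4.1), $\|v-\zeta(p)\|_1\le C\sqrt{F_0(v)}$. Also $|p-p/|p||\le C\sqrt{F_0(v)}$. Finally, $\zeta(p/|p|)$ is a translate of some $z_\omega$, because these connections sweep out the unit sphere minus the wells. The Lipschitz continuity of the label now gives (8.2).

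As a consequence, if $h\ge\eta$ within a small distance $\lambda$ of $\omega(v)$, then
$$F(v)\ge c\min\{\lambda^2,\varepsilon\eta\}.\tag{8.3}$$
Indeed, either $F_0(v)\ge c\lambda^2$, or (8.2) gives $K(v)\ge\eta$ on an interval of fixed length.

**Step 2: The minimizer.** Apply Theorem 3.4, with $\mathcal M^-$ corresponding to the poles and $\mathcal M^+$ to the equator. By Section 7, $U$ is of type (b), up to a horizontal translation. Let $G(y):=\int_y^\infty g$, so that $-G'=\|u'\|^2=2F(u)$.

As in (P3), following a curve $\gamma\subset\mathbb S^2$ through the profiles $z_\omega$ costs at most $C\sqrt\varepsilon\int_\gamma\sqrt h$, up to an arbitrarily small error. Using a meridian, we get $G\le C\sqrt\varepsilon$.

The derivative $\partial_yU$ solves a linear elliptic system with bounded coefficients. Interior estimates give
$$\|u'(y)\|^2\le C\int_{y-1}^{y+1}\|u'\|^2\le C\sqrt\varepsilon .$$
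So Step 1 applies to every slice when $\varepsilon$ is small. The curve $\omega(y):=\omega(u(y))$ satisfies $|\omega'|\le C\|u'\|$. It tends to a pole at $-\infty$ and approaches the equator at $+\infty$.

Since $K\ge0$ has bounded second derivatives, $K(p+q)\le2K(p)+C|q|^2$. By (8.2), the segment from $u(y)$ to a suitable translate of $z_{\omega(y)}$ therefore costs at most $CF(u(y))$. Continuing from there to the equator, minimality gives
$$G\le C_1(-G')+C_1\sqrt\varepsilon\,D_h(\omega).$$
On an interval where $G\ge2C_1\sqrt\varepsilon D_h(\omega)$, we thus have $G\le2C_1(-G')$, and $|\omega'|\le C(-G')/\sqrt G$. Integrating, we obtain
$$G\ge2C_1\sqrt\varepsilon\,D_h(\omega)\ \text{ on }[y,y']\quad\Longrightarrow\quad\int_y^{y'}|\omega'|\le C\sqrt{G(y)}.\tag{8.4}$$

**Step 3: The remaining action decays with the latitude.** Let $y_*\le\infty$ be the first height at which $\omega$ reaches the equator. For $n\ge2$, let $s_n<y_*$ be the first height at which $t=n$. We claim that, for a large constant $C_2$ and small $\varepsilon$,
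$$G(s_n)\le C_2\sqrt\varepsilon\,e^{-n/2}.\tag{8.5}$$

This holds for $n=2$. Suppose that it holds for $n$ and fails for $n+1$. Let $y$ be the last height before $s_{n+1}$ at which $t=n$. By (8.1) and the monotonicity of $G$, (8.4) applies on $[y,s_{n+1}]$ if $C_2$ is large. Hence
$$\frac1n-\frac1{n+1}\le C\big(C_2\sqrt\varepsilon\,e^{-n/2}\big)^{1/2}.$$
For $\varepsilon$ small this is false for all $n\ge2$, which proves (8.5). We now fix $\varepsilon$.

**Step 4: The label does not converge.** Suppose that $\omega(y)$ converges as $y\to\infty$. Then, whether or not $y_*$ is finite, the longitude has a limit $\vartheta_\infty$ as $y\uparrow y_*$, while $t\to\infty$.

Take $\tau$ large with $\tau-\vartheta_\infty\in\frac14+2\pi\mathbb Z$. Between the first height at which $t=\tau$ and $y_*$, we have $|\vartheta-\vartheta_\infty|\le1/8$.

Let $y'$ be the first height at which $t=\tau+\frac12$, and let $y$ be the last earlier height at which $t=\tau$. On $[y,y']$ we have $\psi(t-\vartheta)=0$, so $D_h\le Ce^{-2\tau}$. On this interval $\omega$ travels at least $c\tau^{-2}$, whereas $\sqrt{G(y)}\le Ce^{-\tau/4}$ by (8.5). For large $\tau$, the hypothesis of (8.4) must therefore fail somewhere in $[y,y']$. Hence
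$$G(y')\le Ce^{-2\tau}.$$

After $y'$, the curve crosses the band $\tau+2\le t\le\tau+3$, whose width is at least $c\tau^{-2}$. Within distance $c\tau^{-2}$ of this part of the curve, $\psi(t-\vartheta)=1$. By (8.3), $F(u)\ge c\varepsilon e^{-\tau}$ during the crossing, and so
$$G(y')\ge\int_{y'}^\infty\sqrt{2F(u)}\,\|u'\|\,dy\ge c\sqrt\varepsilon\,\tau^{-2}e^{-\tau/2}.$$
The two bounds are incompatible for large $\tau$. Thus $\omega(y)$ has no limit. Since the label is continuous and invariant under translations, neither has $U(\cdot,y)$, even up to translations. ∎

## Appendix A. Auxiliary results

The following lemma is the mechanism behind the results of [9, 26] for mechanical Lagrangians. We include the short proof in the smooth case.

**Lemma A.1.** *Let $B\subset\mathbb R^n$ be a ball and let $f\in C^\infty(B)$ be non-negative. Suppose that $D:B\to\mathbb R$ satisfies $|D(p)-D(q)|\le C\int_\gamma\sqrt f$ for every Lipschitz curve $\gamma$ in $B$ from $p$ to $q$. Then $D(\{f=0\})$ is Lebesgue negligible.*

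*Proof.* We use induction on $n$, the case $n=0$ being trivial.

A zero of $f$ at which some derivative does not vanish lies on one of the smooth hypersurfaces $\{\partial^\alpha f=0,\ \nabla\partial^\alpha f\ne0\}$. These are covered by countably many smooth Lipschitz images of $(n-1)$-dimensional balls. The pull-backs of $f$ and $D$ satisfy the hypothesis, so the inductive assumption applies to them.

Let $N$ be the set of points of a compact ball $B'\subset B$ at which $f$ vanishes to infinite order. Taylor's formula gives $\sqrt{f(q)}\le C|p-q|^n$ for $p\in N$ and $q\in B'$. Hence $|D(p)-D(q)|\le C|p-q|^{n+1}$. Covering $N$ by $Cr^{-n}$ cubes of side $r$ shows that $D(N)$ has measure at most $Cr$, for every $r>0$. ∎
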